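\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\T{{\mathbb T}}
\def\D{{\mathbb D}}
\def\cl{{\mathfrak c}}
\def\O{{\mathcal O}}
\def\e{{\varepsilon}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\indent\sc Definition}
\newtheorem{remark}[theorem]{\indent\sc Remark}
\newtheorem{example}[theorem]{\indent\sc Example}

\title{On the Lehmer problem for abelian varieties over complex function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
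\maketitle

\noindent{\sc Abstract.} Let $A$ be an abelian variety of dimension $g\ge2$ over the function field $K$ of a complex curve, with monodromy of finite index in the integral symplectic group. We shall prove that a non-torsion point of degree $D$ over $K$ has canonical height $\gg D^{-1/g}$, and that the same holds with the obstruction index in place of $D^{1/g}$. For these varieties this settles the abelian Lehmer problem, in the form conjectured by David and Hindry, with no logarithmic loss. We shall also obtain a best possible bound for the number of torsion points on a subvariety defined over $K$.

The proofs rest on the distribution of the Betti coordinates of the conjugates of a point, which we shall control down to the scale given by the square root of its height.

\section{Introduction}

Let $B$ be a smooth projective complex curve, let $K=\C(B)$, and let $A/K$ be an abelian variety of dimension $g$ with a symmetric ample line bundle $L$. We write $\hat h$ for the associated canonical height on $A(\overline K)$, normalized with respect to $K$. Our concern is how small $\hat h(P)$ can be, for $P$ not torsion, in terms of $D=[K(P):K]$.

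Over some open set $U\subset B$ the variety $A$ extends to a polarized abelian scheme, and $\pi_1(U)$ acts on the first homology group of a fiber. We say that $A$ has {\it big monodromy} if the image $\Gamma$ has finite index in the group of automorphisms of this lattice preserving the polarization. This is the generic situation (see Example \ref{Ex.pencils}), and it implies that $A$ is geometrically simple.

\subsection{Generalities on the Lehmer problem}

\underline{\it Number fields}: Dividing a fixed point by $j$ divides its height by $j^2$ and multiplies its degree by at most $j^{2g}$. So for a simple abelian variety the best one can hope for is $\hat h(P)\gg D^{-1/g}$. David and Hindry \cite{DH} conjectured the more precise inequality
\begin{equation}\label{E.DH}
\hat h(P)\gg\frac1{\delta_L(P)},\qquad \delta_L(P)=\min_V\,(\deg_LV)^{1/\operatorname{codim}V},
\end{equation}
where $V$ runs through the proper subvarieties containing $P$ and defined over the ground field. The number $\delta_L(P)$ is the {\it obstruction index}; taking for $V$ the set of conjugates of $P$ gives $\delta_L(P)\le D^{1/g}$.

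For varieties with complex multiplication they obtained the exponent $1/g$, up to a power of $\log D$. For general varieties Masser's method \cite{Ma} leads to the exponent $2g+1$, again up to logarithms. For elliptic curves, Mello \cite{Me} has recently reached the exponent $1+o(1)$ by means of a supersingular prime.

\medskip
\noindent\underline{\it Function fields}: Over $\C(B)$ there is no Frobenius, and less is known. When the reduction is everywhere good, $D\hat h(P)$ is an intersection number, whence $\hat h(P)\gg1/D$ if the height is not zero. For non-isotrivial elliptic curves the bound $\gg D^{-2}$ is due to Hindry and Silverman \cite{HS}, \cite{Si}. After the work of Looper and Silverman \cite{LS} on abelian surfaces, Looper \cite{Lo} proved
\[
\hat h(P)\gg D^{-2g-3}(\log 2D)^{-2g}
\]
for geometrically simple $A$ with a place of stable bad reduction. In another direction, Looper and Yap \cite{LY} have given lower bounds which are uniform in $A$, for points over a curve of given gonality.

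\subsection{Our results}

\subsubsection{Points of given degree}

\begin{theorem}\label{T.degree}
Suppose that $g\ge2$ and that $A/K$ has big monodromy. There is $c=c(A,L)>0$ such that every non-torsion $P\in A(\overline K)$ satisfies
\[
\hat h(P)\ge c\,[K(P):K]^{-1/g}.
\]
\end{theorem}

\subsubsection{Points on a subvariety}

The next statement contains \eqref{E.DH}.

\begin{theorem}\label{T.sub}
Under the same assumptions there are $c,C>0$, depending only on $A$ and $L$, with the following property. Let $V\subset A$ be a subvariety defined over $K$, of pure codimension $k\ge1$ and degree $d$. Then all points $P\in V(\overline K)$ with $\hat h(P)\le c\,d^{-1/k}$ are torsion, and their number is at most $C\,d^{g/k}$.
\end{theorem}

All the exponents are best possible (Example \ref{Ex.sharp}). We do not treat elliptic curves, or abelian varieties with smaller monodromy; see Remark \ref{R.scope}.

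\subsubsection{The method}

The height of a section is the integral of the Betti form along it. For elliptic schemes this is a theorem of Corvaja, Demeio, Masser and Zannier \cite{CDMZ}, and we shall use the general formula of Gauthier and Vigny \cite{GV}. Thus the conjugates of a point of height $\delta^2$ give a finite subset of a real torus which is invariant under $\Gamma$ up to errors of mean size $\delta$. Exact invariance under monodromy was exploited by Gao and Habegger \cite{GH}, and by Cantat, Gao, Habegger and Xie \cite{CGHX}, for the geometric Bogomolov conjecture. Quantitative rigidity on tori is the subject of \cite{BFLM}, where however a power of the scale is lost.

We shall first show (Theorem \ref{T.dist}) that such a set does not concentrate at any scale larger than $\delta$. Monodromy alone cannot prevent conjugates from being extremely close to each other. We exclude this in Section \ref{S.theta} and \S\ref{S.atoms}, through the curvature of a determinant of theta functions evaluated at a random subset of the conjugates. (Determinants of sections at small points are also central in \cite{Lo} and \cite{LY}, where they enter through the product formula.)

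In Section \ref{S.proof} we shall deduce from Selberg's spectral gap that a well separated set which is almost invariant under $\Gamma$, and not too invariant under translations by $\ell$-torsion, is almost invariant under multiplication by a suitable prime $\ell$. Then $\ell P$ has to be a conjugate of $P$, so that $P$ is torsion.

\section{The Betti map of a set of conjugates}\label{S.Betti}

From now on $g\ge2$, the monodromy is big, and $n=2g$. Implied constants depend only on $A$ and $L$ unless otherwise stated.

The assumptions and conclusions of our theorems are unaffected, apart from the constants, by a finite extension of $K$, an isogeny or a change of $L$. So we suppose that $A$ is principally polarized and that $L$ is the pull-back of the Poincar\'e bundle by the graph of the polarization.

We take $U$ affine and hyperbolic, with universal cover $\D$ of curvature $-1$, and we fix a small closed disk $\Delta\subset\D$. The part of $U$ at distance $>R$ from the image of $\Delta$ has area $\ll e^{-R}$. Integrals over $U$ and its covers refer to the hyperbolic area of $U$. A prime denotes the derivative with respect to a holomorphic coordinate of unit length at the point in question.

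Let $\tau(t)$, $t\in\D$, be a period matrix and let $Y=\operatorname{Im}\tau$. The point $z=a+\tau b$ of $A_t=\C^g/(\Z^g+\tau\Z^g)$ has {\it Betti coordinates} $x=(a,b)\in\T^n=\R^n/\Z^n$, on which $\Gamma\subset\Sp_{n}(\Z)$ acts. We put
\[
|x|_t=|Y^{-1/2}(a+\tau b)|,\qquad \kappa=\frac1{2i}Y^{-1/2}\tau'Y^{-1/2}.
\]
We use the operator norm for elements of $\Sp_n(\R)$, and the Hilbert--Schmidt norm for all other operators. By the Schwarz lemma $\|\kappa\|\ll1$, and $|x|_t$ changes by a factor $e^{O(R)}$ when $t$ moves a distance $R$. Unless otherwise stated, distances on $\T^n$ are Euclidean.

Let $P$ be defined over a finite extension $K'$, corresponding to a possibly ramified cover $U'\to U$, and let $z=a+\tau b$ be a local logarithm of $P$. Put $w=Y^{-1/2}(z'-\tau'b)$. Since $da+\tau\,db=(z'-\tau'b)\,dt$, the number $|w|$ is the speed of the Betti coordinates of $P$ for the norm $|\cdot|_t$. The formula for the height (\cite{CDMZ} for $g=1$, \cite[Theorem B]{GV} in general) reads
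\begin{equation}\label{E.height}
\int_{U'}|w|^2=c\,[K':K]\,\hat h(P),
\end{equation}
with a positive normalizing constant $c$.

\medskip
Until the end of Section \ref{S.dist} we fix $\delta>0$ and a Galois-stable set
\[
X=\{P_1,\dots,P_N\}\subset A(\overline K),\qquad \hat h(P_i)\le\delta^2,
\]
of distinct points. They become sections over a Galois cover $\tilde U\to U$, which may be ramified; no estimate will involve its genus. We write $\Pr$ for the proportion of indices $i$ with a given property.

Take $t_0\in\Delta$ and a point of $\tilde U$, not of ramification, above its image. Let $x_i\in\T^n$ be the Betti coordinates of $P_i$ there. For almost every direction $\vartheta$ the geodesic ray from $t_0$ lifts uniquely to $\tilde U$, and $x_i$ is continued along it. Let $d_i(\vartheta,R)$ be the length of the path which $x_i$ describes up to radius $R$.

\begin{lemma}\label{L.move}
One can choose $t_0\in\Delta$ so that the following hold.

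{\rm(i)} For $R\ge1$, the mean of $d_i(\vartheta,R)^2$ over $i$ and $\vartheta$ is $\ll e^{O(R)}\delta^2$.

{\rm(ii)} For each $\gamma\in\Gamma$ there is a permutation $\pi_\gamma$ of the indices, induced by a Galois automorphism, such that the mean of $\dist(\gamma x_i,x_{\pi_\gamma i})^2$ over $i$ is $\ll\|\gamma\|^{O(1)}\delta^2$.
\end{lemma}

\begin{proof}
The function $E=N^{-1}\sum|w_i|^2$ descends to $U$, where by \eqref{E.height} it has integral $\ll\delta^2$. Averaging over $\Delta$, we find $t_0$ such that $E(t)/\dist(t,t_0)$ has integral $\ll\delta^2$ on the unit ball around $t_0$. The ball of radius $R$ covers each point of $U$ at most $e^{O(R)}$ times. Polar coordinates and Cauchy--Schwarz now give (i).

Let $\sigma$ be one of finitely many generators of $\pi_1(U)$. By (i) there is $t$ within distance $1$ of $t_0$ such that the mean of $d_i^2$ is $\ll\delta^2$ both on the segment to $t$ and on the segment to $\sigma t$. The endpoints of the two lifted segments differ by a Galois automorphism. This gives (ii) for generators. By composition, a word of length $l$ has mean square error $e^{O(l)}\delta^2$. Since $g\ge2$, every $\gamma$ is a word of length $\ll1+\log\|\gamma\|$, by Lubotzky, Mozes and Raghunathan \cite{LMR}.
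\end{proof}

We fix such a $t_0$. Let $\nu$ be the measure giving mass $1/N$ to each $x_i$, also viewed as a periodic measure on $\R^n$. With $B(x,r)$ the closed ball, we put
\[
\nu_i(r)=\nu(B(x_i,r))-1/N.
\]

\section{A determinant of theta functions}\label{S.theta}

In this section $S$ is any subset of $\{1,\dots,N\}$ and $m$ is a positive even integer, which we call the level.

\subsection{A global inequality}

The space $H^0(A_t,L^{m/2})$ has the classical basis
\[
\theta_j(\tau,z)=\sum_{k\in\Z^g+j/m}\exp(\pi imk^T\tau k+2\pi imk^Tz),\qquad j\in(\Z/m)^g.
\]
The invariant metric is $|s|^2e^{-\varphi}$, where $\varphi=2\pi m\,y^TY^{-1}y$ and $y=\operatorname{Im}z$. For the Haar probability measure the $\theta_j$ are orthogonal, each of square norm $\det(2mY)^{-1/2}$. So, up to scale, these spaces are locally identified with the fixed Hilbert space $\C^{m^g}$.

Let $I$ be the subspace of sections vanishing at the points $z_i$ given by $P_i$, $i\in S$. We discard the finitely many points of $\tilde U$ where $\dim I$ jumps, where two of the $P_i$ meet, or where the cover ramifies. By the heat equation, if $s$ has constant coefficients then the derivative of $s(\tau(t),z_i(t))$ is
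\[
D_is=\Big(z_i'^T\partial+\frac1{4\pi im}\partial^T\tau'\partial\Big)s\,(z_i).
\]
Hence the second fundamental form of $I$ is, up to sign, the operator
\[
T:I\to I^\perp,\qquad (Ts)(z_i)=D_is\quad(i\in S).
\]
We put $\omega_i=\sqrt{\pi m}\,w_i$.

\begin{proposition}\label{P.global}
We have $\displaystyle\int_{\tilde U}\Big(\|T\|^2-\frac{|S|}2\|\kappa\|^2\Big)\le\int_{\tilde U}\sum_{i\in S}|\omega_i|^2$.
\end{proposition}

\begin{proof}
Passing to a subset of $S$ with the same $I$, we may suppose that the evaluations at the $z_i$ are generically independent. Let $\Phi$ be the logarithm of their Gram determinant for the invariant metric; it is a well-defined function on $\tilde U$. Locally, with $\Theta_i=(\theta_j(\tau,z_i))_j$,
\[
\Phi=\log\Big\|\bigwedge_{i\in S}\Theta_i\Big\|^2+\frac{|S|}2\log\det(2mY)-\sum_{i\in S}\varphi(\tau,z_i).
\]
The first term is subharmonic, and outside the discarded points $\partial_t\bar\partial_t$ sends it to $\|T\|^2$. Direct differentiation gives $\partial_t\bar\partial_t\log\det Y=-\|\kappa\|^2$ and $\partial_t\bar\partial_t\varphi(\tau,z_i)=|\omega_i|^2$. Therefore, as distributions,
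\begin{equation}\label{E.lap}
\partial_t\bar\partial_t\Phi\ge\|T\|^2-\tfrac12|S|\|\kappa\|^2-\sum|\omega_i|^2,
\end{equation}
and the negative terms are integrable.

Let $u$ be a parameter at a puncture of $\tilde U$. The injectivity radius of the fiber is bounded below by a negative power of $\log|1/u|$. So the mean value inequality and Hadamard's inequality give $\Phi\le O_{m,S}(\log\log|1/u|)$. After adding a local potential for the negative terms in \eqref{E.lap}, the function $\Phi$ thus extends subharmonically across the puncture. Hence \eqref{E.lap} holds on the complete curve, where its left side has total mass zero.
\end{proof}

\subsection{The local model}

We shall see that an isolated point contributes about $\frac12\|\kappa\|^2$ to $\|T\|^2$, and that two close points contribute more than twice this.

Fix $t$ and a point $z_0=a_0+\tau b_0$. Put $\zeta=\sqrt{\pi m}\,Y^{-1/2}(z-z_0)$; distances measured in $\zeta$ will be called {\it rescaled}. Let $dV$ be $\pi^{-g}$ times Lebesgue measure in $\zeta$, which is $m^g$ times the Haar measure. We write
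\[
s=fe^{q},\qquad q=\tfrac12\varphi(z_0)-2\pi im\,b_0^T(z-z_0)-\tfrac12\zeta^T\zeta,
\]
so that $|s|^2e^{-\varphi}=|f|^2e^{-|\zeta|^2}$. If $s$ vanishes at $z_i$, with coordinate $\zeta_i$, substitution gives
\begin{equation}\label{E.D}
e^{-q}D_is=\big(\tfrac12\partial^T\kappa\,\partial+\xi_i^T\partial\big)f\,(\zeta_i),\qquad \xi_i=\omega_i-\kappa\bar\zeta_i,
\end{equation}
the derivatives being now with respect to $\zeta$.

Consider the Fock space of entire functions with $\int|f|^2e^{-|\zeta|^2}dV<\infty$. In it, differentiation is adjoint to multiplication by $\zeta$, and $v_i=\exp(\bar\zeta_i^T\zeta)$ represents evaluation at $\zeta_i$. For $\cl\subset S$ let $\mathcal E_\cl$ be the span of the $v_i$, $i\in\cl$. Let $T_\cl:\mathcal E_\cl^\perp\to\mathcal E_\cl$ send $f$ to the function whose value at each $\zeta_i$ is the right side of \eqref{E.D}.

\begin{lemma}\label{L.fock}
If $|\zeta_i|\le\e\le1$ for all $i\in\cl$, then
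\[
\|T_\cl\|^2\ge(\tfrac12-3\e^2)|\cl|\,\|\kappa\|^2-\sum_{i\in\cl}|\omega_i|^2.
\]
If moreover $\cl=\{1,2\}$ and $\zeta_1=0$, one may add to the right side the quantity
\[
G_\cl=\frac{|\kappa\bar\zeta_2|^2+|(\xi_2-\xi_1)^\perp|^2}{2|\zeta_2|^2},
\]
where $\perp$ denotes the component orthogonal to $\zeta_2$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the projection on $\mathcal E=\mathcal E_\cl$, let $M$ be multiplication by $\frac12\zeta^T\bar\kappa\zeta$, and define $Z$ on $\mathcal E$ by $Zv_i=(\bar\xi_i^T\zeta)v_i$. Then $T_\cl^*=(1-\Pi)(M+Z)$. All norms and traces below are taken on $\mathcal E$.

The $v_i$ are eigenvectors of $M^*=\frac12\partial^T\kappa\,\partial$, so $M^*$ preserves $\mathcal E$. Hence
\[
\|(1-\Pi)M\|^2=\tr\Pi[M^*,M]=\tfrac12|\cl|\,\|\kappa\|^2+\sum_f\|\kappa\,\partial f\|^2,
\]
where $f$ runs through an orthonormal basis of $\mathcal E$. For the same reason the mixed term is
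\[
\tr\Pi M^*(1-\Pi)Z=\tr\Pi(M^*Z-ZM^*)=\sum_i\bar\xi_i^T\kappa\bar\zeta_i.
\]
Twice its modulus is at most $\sum|\omega_i|^2+3\e^2|\cl|\,\|\kappa\|^2$. This gives the first assertion.

For the second, we retain the contribution to $\|\kappa\,\partial f\|^2$ and $\|(1-\Pi)Zf\|^2$ of the unit vector $f=(v_2-1)/(e^{|\zeta_2|^2}-1)^{1/2}$. The former is at least $|\kappa\bar\zeta_2|^2/|\zeta_2|^2$. The linear forms vanishing at $\zeta_2$ lie in $\mathcal E^\perp$, and projection on them shows that the latter is at least $|(\xi_2-\xi_1)^\perp|^2/(e^{|\zeta_2|^2}-1)$.
\end{proof}

\subsection{Comparison with the local model}

Let now $m=(g+1)m_1$ with $m_1$ even, and let $I_1,T_1$ be the above objects at level $m_1$. Rescaled distances and $dV$ still refer to level $m$, and all norms are taken for $dV$. Let $\psi$, respectively $\psi^*$, be the sum of the pointwise square norms of an orthonormal basis of $I_1^\perp$, respectively $I_1$. Thus
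\begin{equation}\label{E.psi}
\int\psi\,dV\le|S|.
\end{equation}
We take an integer $k\ge1$ and a sufficiently large $\rho\ge120k$, and we suppose that the rescaled injectivity radius of $A_t$ exceeds $\rho$. The reproducing kernel is the periodization of a Gaussian, so $\psi+\psi^*\asymp1$. Below, $c_0>0$ is a sufficiently small constant depending on $g$.

\begin{definition}
A set $\cl\subset S$ of at most $k$ indices, one of which is marked as its center, is {\it admissible} at $t$ if the following hold. Its points are within rescaled distance $1$ of the center; the ball of rescaled radius $\rho$ around the center contains no other point of $S$; and the integral of $\psi$ on this ball is at most $c_0\rho$. We then form $T_\cl$ with $z_0$ at the center.
\end{definition}

\begin{lemma}\label{L.local}
For any family of admissible sets whose balls are disjoint,
\[
\|T\|^2\ge(1-O(1/\rho))\sum_\cl\|T_\cl\|^2.
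\]
\end{lemma}

\begin{proof}
Put $R=\rho/2$ and $d=3k$. Let $\mathcal W_\cl$ be spanned by the products of the $v_i$, $i\in\cl$, with polynomials of degree at most $2$, and let $f\in\mathcal W_\cl$ have norm $1$.

On each complex line through $0$, the function $f$ satisfies a monic linear differential equation of order $d$ with characteristic roots in the closed unit disk, hence with $j$-th coefficient at most $d^j/j!$. Its derivatives of order $j<d$ at $0$ are at most $\sqrt{j!}$. By induction, those of every order $j$ are at most $(2d)^j$. So the homogeneous components of $f$ satisfy
\[
\|f_j\|^2\le(j+g)^g(2d)^{2j}/j!.
\]
On homogeneous polynomials of degree $j$, the square norm on the ball of radius $R$ is $c_j$ times the full one, where $c_j=\int_0^{R^2}u^{j+g-1}e^{-u}du/(j+g-1)!$. We have $1-c_j\ll R^{-2}$ for $j\le R^2/2$, and always $c_j\ge e^{-R^2}R^{2j}/(j+g)!$. Since $R\ge20d$, it follows that
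\begin{equation}\label{E.tail}
\sum_j(c_j^{-1}-1)\|f_j\|^2\ll\rho^{-2}.
\end{equation}

This has two consequences. First, $f$ has norm $O(1/\rho)$ outside the ball of radius $R$. Second, for $F$ holomorphic on that ball, the pairing $\sum_j\langle F_j,f_j\rangle$ is at most $1+O(1/\rho)$ times the norm of $F$ on the ball. Let $\operatorname{Res}$ send a section of level $m$ to the element of $\bigoplus\mathcal W_\cl$ with the same $2$-jets at the $\zeta_i$. As the balls are disjoint, the second consequence shows that $\operatorname{Res}$ has operator norm at most $1+O(1/\rho)$. For $s\in I$, formula \eqref{E.D} shows that $(\bigoplus T_\cl)\operatorname{Res}s$ is the projection of $\operatorname{Res}Ts$ on $\bigoplus\mathcal E_\cl$.

We now construct an approximate inverse of $\operatorname{Res}$ on $\mathcal N=\bigoplus(\mathcal W_\cl\cap\mathcal E_\cl^\perp)$. Around each center, some shell of width $3$ between the radii $R$ and $\rho$ carries an integral $\ll c_0$ of $\psi$. By the mean value inequality $\psi\ll c_0$, hence $\psi^*\gg1$, on its middle third. Let $\chi_\cl$ be a cut-off function with bounded gradient, equal to $1$ inside this middle shell and to $0$ outside it.

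Multiplying the metric of level $m$ by $(\psi^*)^{-g}$ gives a singular metric whose curvature is at least that of level $m-gm_1=m_1$. Let $f=(f_\cl)\in\mathcal N$. The H\"ormander--Demailly theorem \cite{De} gives $u$ with $\bar\partial u=\bar\partial\sum\chi_\cl f_\cl$ and
\[
\int|u|^2(\psi^*)^{-g}dV\ll\sum_\cl\int|f_\cl\,\bar\partial\chi_\cl|^2(\psi^*)^{-g}dV\ll\rho^{-2}\|f\|^2,
\]
where $|\cdot|$ is the pointwise norm. Near each $z_i$, $i\in S$, the section $u$ is holomorphic and $(\psi^*)^{-g}\gg|z-z_i|^{-2g}$ is not integrable; so $u(z_i)=0$. Also $\|u\|\ll\|f\|/\rho$, since $\psi^*\ll1$.

Taking the minimal solution $u$, we obtain a linear map $J:\mathcal N\to I$, $Jf=\sum\chi_\cl f_\cl-u$. In operator norm, $J$ is at most $1+O(1/\rho)$ and $\operatorname{Res}J=1+O(1/\rho)$ on $\mathcal N$. Finally $T_\cl$ vanishes on $\mathcal W_\cl^\perp$, so $\sum\|T_\cl\|^2$ may be computed on $\mathcal N$. There $\bigoplus T_\cl$ is the projection of $\operatorname{Res}\,T\,J\,(\operatorname{Res}J)^{-1}$, and the lemma follows.
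\end{proof}

We shall need admissibility along a whole segment. For this we regard $\psi$ as a function of $t$ and of the Betti coordinates $x$.

\begin{lemma}\label{L.max}
Let $\sigma$ be a geodesic segment of length $\asymp1$, avoiding the discarded points, along which the assumption on the injectivity radius holds. Then
\[
\int_{\T^n}\sup_{t\in\sigma}\psi(t,x)\,dV(x)\ll|S|+\int_\sigma\|T_1\|^2.
\]
\end{lemma}

\begin{proof}
We work at level $m_1$. Let $\Pi$ be the projection of $\C^{m_1^g}$ on $I_1^\perp$. Up to a factor independent of $t$ and $x$, the function $\sqrt\psi$ is the norm of $\lambda_x\circ\Pi$, where
\[
\lambda_x(s)=(\det Y)^{1/4}e^{\pi im_1b^T\tau b}s(\tau,a+\tau b).
\]
We differentiate along $\sigma$ with $x$ fixed. The derivative of $\Pi$ has norm $\ll\|T_1\|$. In the local coordinates centered at $x$, the heat equation expresses the derivative of $\lambda_x(s)$ through $\frac12\partial^T\kappa\,\partial(fe^{-\zeta^T\zeta/2})(0)$ and a bounded multiple of $f(0)$. With the normalization of $\sqrt\psi$, it is therefore $\ll$ the norm of $s$ on the rescaled unit ball around $x$. Summing over an orthonormal basis of $I_1^\perp$ we get
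\[
\int\Big|\frac d{dt}\sqrt\psi\Big|^2dV\ll\|T_1\|^2+|S|.
\]
We conclude by \eqref{E.psi} and the Sobolev inequality on $\sigma$.
\end{proof}

\section{Distribution of small points}\label{S.dist}

The main result of this section is the following. We stress that the constants do not depend on $X$ or $\delta$.

\begin{theorem}\label{T.dist}
There are $\alpha>0$ and $M_0$ such that, for every $M\ge M_0$,
\[
\Pr\big(\nu_i(M\delta)>M^{n+1}\delta^n\big)\le M^{-\alpha}.
\]
\end{theorem}

The proof is an induction on the scale, for which we prepare three estimates.

\subsection{Clusters}\label{S.atoms}

Let $W$ be sufficiently large. By Lemma \ref{L.move} there is a constant integer $C_1$ such that the mean of $d_i(\vartheta,\log W)$ is at most $W^{C_1}\delta$, and such that $|\cdot|_t$ is within a factor $W^{C_1}$ of the Euclidean norm when $\dist(t,t_0)\le\log W$. Put $C_2=2C_1+6$.

\begin{proposition}\label{P.atoms}
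Let $a\ge1/N$, let $W^{2C_2}\delta\le r\le1/4$, and put $r_-=rW^{-C_2}$. Call $i$ regular if
\[
\nu(B(x_i,r))\le Wa,\qquad \nu_i(r)-\nu_i(r_-)\le a/W.
\]
Then
\[
\Pr\big(i\text{ is regular and }a\le\nu_i(r_-)<2a\big)\ll\Pr(i\text{ is not regular})+1/W.
\]
\end{proposition}

\begin{proof}
Call the two proportions $\e_1$ and $\e_2$. We choose $S$ at random, taking each index independently with probability $p=1/(4Na)$. Put $k=W^2$ and $\rho=W^3$. Choose $m$ divisible by $2(g+1)$ such that $(\pi m)^{-1/2}$ lies between $\frac12rW^{-C_1-4}$ and $rW^{-C_1-4}$. Then $m\delta^2\ll1/W$. For $\dist(t,t_0)\le\log W$, a ball of rescaled radius $\rho$ has Euclidean radius at most $r/W$, and a Euclidean distance $3r_-$ is a rescaled distance at most $1/W$.

\smallskip
{\it Step 1: clusters at $t_0$.} Call $i\in S$ central if $B(x_i,r)$ contains at most $k$ points of $S$, all in $B(x_i,r_-)$. By Markov's inequality, a regular index in $S$ is central with probability $1-O(1/W)$. Take a maximal family of central indices with mutual distances $>r_-$, hence $>r$. With these as centers, the points of $S$ in the balls of radius $r_-$ form disjoint {\it clusters}, containing all central indices. So the expected number of elements of $S$ outside the clusters is $\ll pN(\e_2+1/W)$.

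If $a\le\nu_i(r_-)<2a$, then with probability at least $1/8$ exactly one other point of $B(x_i,r_-)$ is chosen. Hence the expected number of clusters with two elements is at least $pN(\e_1/16-O(1/W))$.

\smallskip
{\it Step 2: clusters along a ray.} Fix a direction $\vartheta$ and follow the ray up to radius $\log W$. Call $j\in S$ fast if $d_j>r_-$. Discard every cluster for which a fast point meets the fixed ball of radius $r/3$ around the initial position of the center. A fast point meets $\ll d_j/r_-$ of these disjoint balls. So, on average over $S$ and $\vartheta$, the discarded clusters contain
\[
\ll kpNW^{C_1}\delta/r_-\ll pN/W^2
\]
elements.

At every $t$ on the ray, the remaining clusters satisfy the first two conditions for admissibility, with disjoint balls and with $|\zeta_i|\le1/W$. By \eqref{E.psi} the third condition fails for $\ll|S|/\rho$ of them, and these contain $\ll|S|/W$ elements. Let $\beta(t)$ be the number of elements of $S$ which are not in a remaining cluster admissible at $t$. Lemmas \ref{L.fock} and \ref{L.local} give
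\[
\|T\|^2-\tfrac12|S|\|\kappa\|^2\ge\tfrac12\sum_\cl G_\cl-\sum_{i\in S}|\omega_i|^2-O\big(\beta(t)+|S|/W\big),
\]
the first sum being over such clusters with two elements.

\smallskip
{\it Step 3: integration.} The law of $S$ is Galois-invariant. So in Proposition \ref{P.global} the expected integrands descend to $U$, and we may integrate them over the Dirichlet domain centered at $t_0$, along the rays. The part beyond radius $\log W$ has area $\ll1/W$, and there we use only $\|T\|^2\ge0$. On the rest, the area element is at most $W$ times that given by radius and angle; this factor is needed only for the discarded clusters. By \eqref{E.height} the expected integral of $\sum_S|\omega_i|^2$ is $\ll pNm\delta^2$. We obtain
\begin{equation}\label{E.gain}
\mathbb E\int\sum_\cl G_\cl\ll pN(\e_2+1/W).
\end{equation}

\smallskip
{\it Step 4: the contribution of a pair.} Let $\sigma$ be the part of the ray between the radii $\varrho/2$ and $\varrho$, where $\varrho$ is a constant smaller than the injectivity radius of $U$ on $\Delta$. Proposition \ref{P.global} at level $m_1$ gives $\mathbb E\int_U\|T_1\|^2\ll pN$. By Lemma \ref{L.max}, on average over $S$ and $\vartheta$, only $O(pN/\rho)$ of the remaining clusters fail to be admissible on the whole of $\sigma$. In view of Step 1 and \eqref{E.gain}, it suffices to prove that $\int_\sigma G_\cl\gg1$ for a pair admissible on $\sigma$.

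Let $z(t)\ne0$ be the small logarithm of the difference of its two points. Put
\[
\iota(z)=(-\bar\tau Y^{-1}z,\;Y^{-1}z)\in F_t=\{(a,b)\in\C^n:a+\bar\tau b=0\}.
\]
With $\nabla z=z'-\tau'Y^{-1}z/(2i)$ we have
\[
\xi_2-\xi_1=\sqrt{\pi m}\,Y^{-1/2}\nabla z,\qquad \partial_t\iota(z)=\iota(\nabla z),\qquad |\bar\partial_t\iota(z)|\ll|\overline{\tau'}Y^{-1}z|.
\]
So the squared speed of the point $[\iota(z)]$ in the fixed projective space $\mathbb P(\C^n)$ is $\ll G_\cl$.

A vector lying in $F_t$ for all $t\in\sigma$ lies in $F_t$ for all $t\in\D$, by the identity theorem. Such vectors form a proper $\Gamma$-invariant subspace, which is zero. Thus the $\mathbb P(F_t)$, $t\in\sigma$, have no common point. The possible segments $\sigma$ form a compact family, so any path lying in $\mathbb P(F_t)$ at each time $t\in\sigma$ has length $\gg1$. Cauchy--Schwarz completes the proof.
\end{proof}

\subsection{Two consequences of monodromy}

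We fix a sufficiently large $C_0=C_0(n)$. In particular $\nu(B(x,r))\le C_0r^n$ whenever $r\ge1/10$. We call $i$ {\it good at scale $r$} if $\nu(B(x_i,r))\le C_0r^n$.

\begin{lemma}\label{L.up}
There is a constant $c_1\in(0,1/2]$ with the following property. Let $\Lambda\ge1$, $Q\ge2$, and suppose that $\nu(B(x_i,r))\le\Lambda r^n$ except for a proportion $\e$ of the indices. Then
\[
\Pr(i\text{ is not good at scale }Qr)\ll\e+\Lambda Q^{-c_1}+\delta/r.
\]
\end{lemma}

\begin{proof}
We may suppose that $r_1=Qr<1/10$. Let $Z$ be the set of those $x_i$ which are not good at scale $r_1$. Let $f:\T^n\to[0,1]$ be $1/r_1$-Lipschitz, equal to $1$ within distance $r_1$ of $Z$ and to $0$ beyond distance $2r_1$. A maximal family of disjoint balls of radius $r_1$ centered in $Z$ shows that $\int f\,dx\le\frac12\int f\,d\nu$, as $C_0$ is large. So
\[
\nu(Z)\le2\Big(\int f\,d\nu-\int f\,dx\Big).
\]

Let $\mathcal P$ be the averaging operator for a finite symmetric generating set of $\Gamma$ containing $1$. The group $\Gamma$ has property (T) (see \cite{BHV}) and acts ergodically on $\T^n$. Hence $\mathcal P$ is a strict contraction on the $L^2$ functions of mean zero. Take $j=\lfloor c\log Q\rfloor$, with $c$ so small that $f,\dots,\mathcal P^jf$ have Lipschitz constant at most $Q^{-1/2}/r$. By Lemma \ref{L.move}(ii), replacing $f$ by $\mathcal P^jf$ changes $\int f\,d\nu$ by $O(\delta/r)$.

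The function $h=\mathcal P^jf-\int f\,dx$ satisfies $|h|\le1$ and $\|h\|_2\ll Q^{-c_1}$, for a suitable $c_1$. Moreover $|h(x_i)|$ exceeds the mean of $|h|$ on $B(x_i,r/2)$ by at most $Q^{-1/2}$. In any ball of radius $r/2$ the non-exceptional indices have mass at most $\Lambda r^n$. Therefore $\int|h|\,d\nu\ll\e+Q^{-1/2}+\Lambda Q^{-c_1}$.
\end{proof}

\begin{lemma}\label{L.down}
Suppose that all but a proportion $\e$ of the indices are good at scale $r_1$. Then for $\Lambda\ge1$ and $0<s\le r_1/4$,
\[
\Pr\big(\nu_i(s)-\nu_i(s/2)>\Lambda s^n\big)\ll\e+1/\Lambda+(r_1/s)^{O(1)}\delta/s.
\]
\end{lemma}

\begin{proof}
Put $H=r_1/(2s)$ and $\Gamma_H=\{\gamma\in\Gamma:\|\gamma\|\le H\}$, a set stable under inversion. We first claim that, for $v\ne0$ and $\eta>0$,
\begin{equation}\label{E.count}
\#\{\gamma\in\Gamma_H:|\gamma v|\le\eta H|v|\}\ll\eta^g\,|\Gamma_H|.
\end{equation}
Since $\Gamma$ is discrete, the left side is $\ll$ the Haar measure of the corresponding subset of $\Sp_n(\R)$, with $2H$ for $H$. We use Cartan coordinates, with singular values $e^{\pm u_j}$ and $u_1\ge\dots\ge u_g\ge0$. The Haar density is $\ll\prod e^{2(g-j+1)u_j}$. The maximal compact subgroup is transitive on the sphere, so for given $u_j$ the condition on $v$ has probability $\ll\prod(\eta He^{-u_j})$. Integration gives $\ll\eta^gH^{g(g+1)}$. On the other hand $|\Gamma_H|\asymp H^{g(g+1)}$ by the counting of lattice points \cite{DRS}. This proves \eqref{E.count}. We fix $\eta_0\in(0,1)$ for which the proportion in \eqref{E.count} is at most $1/2$.

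Let $\mathcal I$ be the set of good indices satisfying the inequality in the statement. We choose an index $i$ and $\gamma\in\Gamma_H$ uniformly and independently. If $i\in\mathcal I$, we also choose uniformly a point $x_j$ of the periodic configuration for which $v=x_j-x_i$ has $s/2<|v|\le s$. Given $i$, each choice has probability at most $1/(N\Lambda s^n)$. At most $C_0Nr_1^n$ good points lie within distance $s$ of a given point, so each index occurs as $j$ with probability $\ll H^n/N$.

Consider the event that $i\in\mathcal I$, that $|\gamma v|>\eta_0H|v|$, that $i'=\pi_\gamma i$ is good, and that the errors in Lemma \ref{L.move}(ii) for $i$ and $j$ are at most $\eta_0s/(8H)$. Its probability is at least
\[
\tfrac12\Pr(\mathcal I)-\e-O(H^{O(1)}\delta/s).
\]
On this event a lift of $x_{\pi_\gamma j}$ differs from $x_{i'}$ by a vector $v'$ with $|v'-\gamma v|\le\eta_0s/(4H)$; we choose the lifts compatibly with translations by $\Z^n$. Then
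\[
\eta_0Hs/4\le|v'|\le r_1,\qquad|\gamma^{-1}v'|\le2s.
\]
The original choices are determined by $\gamma$, by $i'$ and by this lifted point. There are at most $C_0N^2r_1^n$ possibilities for the last two, and for each of them \eqref{E.count} allows a proportion $\ll H^{-n}$ of the $\gamma$. So the event has probability
\[
\ll N^2r_1^n\cdot H^{-n}\cdot\frac1{N^2\Lambda s^n}\ll\frac1\Lambda.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{T.dist}}

Let $\beta\in(0,1/4)$ be a sufficiently small constant and let $\alpha=c_1\beta/4$. For $r\ge M_0\delta$ consider the assertion
\[
(*)_r\qquad\Pr\big(\nu_i(r)>\Lambda r^n\big)\le\Lambda^{-1/2},\quad\text{where }\Lambda=\Lambda(r)=(r/\delta)^{2\alpha}.
\]
It is trivial for $r\ge1$. Put $Q=(r/\delta)^\beta$ and $r'=r/Q$. We claim that $(*)_r$ implies $(*)_{r'}$, provided $\Lambda r^n\ge1/N$. We may suppose that $r'<1$.

Lemma \ref{L.up} applies with $2\Lambda$, and $\Lambda Q^{-c_1}=1/\Lambda$. So all but a proportion $O(\Lambda^{-1/2})$ of the indices are good at scale $r_1=Qr$.

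Let $W\asymp Q^{2n+1}$ be a power of $2$, and put $r_+=r'/W$, $r_-=r_+W^{-C_2}$. We apply Lemma \ref{L.down}, with $\Lambda^{1/2}$ for $\Lambda$, to the $O(\log Q)$ radii $2^{-j}r'$ between $r_-$ and $r'$. Its last error term is $Q^{O(1)}\delta/r$, which is at most $\Lambda^{-1/2}$ because $\beta$ is small. Hence, outside a proportion $O(\Lambda^{-1/2}\log Q)$, the index $i$ is good at scale $r_1$ and
\begin{equation}\label{E.annuli}
\nu_i(r')-\nu_i(r_-)\le2\Lambda^{1/2}r'^n,\qquad \nu_i(r_+)-\nu_i(r_-)\le2\Lambda^{1/2}r_+^n\le r'^n/W.
\end{equation}

Since $C_0r_1^n\le Wr'^n$, such an index is regular in the sense of Proposition \ref{P.atoms}, for the radius $r_+$ and every $a\ge a_0=\max(r'^n,1/N)$. The condition on $\delta$ there holds, again because $\beta$ is small. We apply the proposition to the $O(\log Q)$ values $a=2^ja_0\le C_0r_1^n$. Outside a proportion $O(\Lambda^{-1/2}\log^2Q)$ we get $\nu_i(r_-)<a_0$. As $\nu_i(r_-)$ is a multiple of $1/N$, this gives $\nu_i(r_-)\le r'^n$, and by \eqref{E.annuli}
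\[
\nu_i(r')\le3\Lambda^{1/2}r'^n\le\Lambda^{1-\beta}r'^n.
\]
Now $\Lambda(r')=\Lambda^{1-\beta}$, and for $M_0$ large the exceptional proportion is at most $\Lambda^{-(1-\beta)/2}$. This proves the claim.

Define $r_j=\delta M^{(1-\beta)^{-j}}$ for $j\ge0$, so that $r_{j+1}'=r_j$. Starting with a large $j$ we descend by the claim. Either we reach $(*)_{r_0}$, which implies the theorem, or we reach $(*)_{r_j}$ with $\Lambda(r_j)r_j^n<1/N$. In the latter case $\nu_i(r_j)=0$ outside a proportion $M^{-\alpha}$, and the theorem follows as well. \qed

\section{Points of given degree}\label{S.proof}

\subsection{Preliminaries}

By the congruence subgroup property \cite{BMS}, $\Gamma$ contains the principal congruence subgroup $\Gamma(q)$ of $\Sp_n(\Z)$ for some $q$. We fix a prime $\ell\equiv1\pmod q$, sufficiently large in terms of $n$. Then $\Gamma$ surjects on $\Sp_n(\mathbb F_\ell)$, so the Galois group of $K$ is transitive on $A[\ell]\setminus\{0\}$.

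\begin{lemma}\label{L.reduce}
For each $P\in A(\overline K)$ there is a multiple $P'=\ell^jP$, with set of conjugates $\O$, such that
\[
\hat h(P')^g[K(P'):K]\ll_\ell\hat h(P)^g[K(P):K]
\]
and such that $H_y=\{u\in A[\ell]:y+u\in\O\}$ is a proper subgroup of $A[\ell]$ for every $y\in\O$.
\end{lemma}

\begin{proof}
Put $K_j=K(\ell^jP)$ and $E=K(A[\ell])$. The fields $K_j\cap E$ decrease, so $K_j\cap E=K_{j+1}\cap E$ for all but $O_\ell(1)$ values of $j$. For such $j$, the conjugates of $\ell^jP$ over $K_{j+1}$ are the same as over $K_{j+1}E$. They therefore form a coset of a subgroup $H$ of $A[\ell]$, of order $[K_j:K_{j+1}]$.

The degrees cannot decrease forever, so there is a first such $j$ with $H\ne A[\ell]$. For this $j$ we have $[K_j:K]\ll_\ell\ell^{-nj}[K_0:K]$, while $\hat h(\ell^jP)^g=\ell^{nj}\hat h(P)^g$. The $H_y$ are the conjugates of $H$.
\end{proof}

For $1\le j\le n$ let $\lambda_j$ be the map, on $\Z^n$ or on $\T^n$, which multiplies the $j$-th coordinate by $\ell$ and fixes the others. The coordinates form $g\ge2$ hyperbolic pairs. We choose an index $j^*$ in a pair not containing $j$, and for $r>0$ we put
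\[
\Omega_j=\{\xi\in\Z^n:\ |\xi|\le\ell/r,\quad|\xi_{j^*}|\ge1/(\ell r),\quad\ell\nmid\xi_{j^*}\}.
\]

\begin{lemma}\label{L.selberg}
There are a finite set $\Sigma\subset\Gamma(q)$ and a number $C_3$, depending only on $n,q,\ell$, such that for all $r>0$ and all $F:\Z^n\to\C$,
\[
\sum_{\xi\in\Omega_j}|F(\lambda_j\xi)-F(\xi)|^2\le C_3\sum_{\gamma\in\Sigma}\ \sum_{|\xi|\le C_3/r}|F(\gamma\xi)-F(\xi)|^2.
\]
\end{lemma}

\begin{proof}
In this proof constants may depend on $\ell$. Write $a=\xi_{j^*}$ and $c=\xi_j$, and let $b,d$ be, up to sign, their partners, so that the symplectic form is $ab'-a'b+cd'-c'd+\cdots$. We fix $a$ and the $n-4$ other coordinates, at values occurring in $\Omega_j$, and sum over them at the end.

The maps
\[
(b,c,d)\mapsto(b+vc-ud+wa,\ c+ua,\ d+va),\qquad u,v,w\in q\Z,
\]
form a Heisenberg subgroup of $\Gamma(q)$. Each of its orbits has a unique representative in $[0,q|a|)^3$; let $\mathcal R$ be the finite set of orbits. Taking $u,v\in qa\Z$ and $w=(ud-vc)/a$, we see that the orbit of $(b,c,d)$ does not change when $(c,d)$ is altered modulo $qa^2$.

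The level $q$ subgroup $\Gamma_2(q)$ of $\SL_2(\Z)$, acting on $(c,d)$, normalizes the Heisenberg group. So it acts on $\mathcal R$ through a congruence quotient. By Selberg's theorem, in the form of property $(\tau)$ (see \cite{Lu}), every function $f$ on $\mathcal R$ satisfies
\begin{equation}\label{E.tau}
\sum_{\mathcal R}|f-f_0|^2\ll\sum_\gamma\sum_{\mathcal R}|f\circ\gamma-f|^2,
\end{equation}
uniformly in $a$. Here $f_0$ is the mean of $f$ on each $\Gamma_2(q)$-orbit, and $\gamma$ runs through a fixed finite generating set.

We claim that $(b,c,d)$ and $(b,\ell c,d)$ give the same $\Gamma_2(q)$-orbit in $\mathcal R$. Choose $\sigma\in\SL_2(\Z)$ whose first column has $(c,d)$ as a multiple. As $\ell\nmid qa$, the matrix
\[
\operatorname{diag}(\ell,1)\,\sigma\operatorname{diag}(1,\ell^{-1})\,\sigma^{-1}
\]
lies in $\SL_2(\Z/qa^2)$. It is the identity modulo $q$ and sends $(c,d)$ to $(\ell c,d)$. Lifting it to $\Gamma_2(q)$ proves the claim.

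Now let $f$ be given by the values of $F$ at the representatives. Since $|a|\asymp1/r$, a vector of norm $\ll1/r$ is obtained from its representative with bounded $u,v,w$. So each $f(\gamma o)-f(o)$ in \eqref{E.tau} has the form $F(\gamma'\eta)-F(\eta)$, where $\eta$ represents $o$ and $\gamma'$ lies in a fixed finite subset of $\Gamma(q)$. The same holds for the difference between $F$ and $f$ at $\xi$ and at $\lambda_j\xi$, for $\xi\in\Omega_j$, and each element of $\mathcal R$ arises from boundedly many such vectors. By the claim $f_0$ takes the same value at $\xi$ and $\lambda_j\xi$, and the lemma follows from \eqref{E.tau}.
\end{proof}

\subsection{Proof of Theorem \ref{T.degree}}

Suppose that there is a sequence of non-torsion points $P$, of degree $D$, with $D\hat h(P)^g\to0$. By Lemma \ref{L.reduce} we may suppose that, for the set $\O$ of conjugates of $P$, all $H_y$ are proper subgroups. By transitivity, for each nonzero $u\in A[\ell]$,
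\begin{equation}\label{E.shift}
\#\{y\in\O:y+u\in\O\}=D\,\frac{|H_P|-1}{\ell^n-1}\le D/\ell.
\end{equation}

We apply Theorem \ref{T.dist} to
\[
X=(\O+A[\ell])\cup\ell\O,
\]
which has $N\le(\ell^n+1)D$ elements. We choose $\delta>0$ with $\delta^2\ge\ell^2\hat h(P)$ and $D\delta^n\to0$, and we let $M\to\infty$ so slowly that $NM^{n+1}\delta^n<1$. We denote points of $X$ and their Betti coordinates at $t_0$ by the same letter. Let $\O_0$ be the set of $y\in\O$ at distance $>M\delta$ from every other element of $X$. The theorem gives $|\O_0|=(1-o(1))D$. Here and below $o(1)$ refers to the sequence, with $\ell$ fixed, while the constants in $O(\cdot)$ depend only on $n$.

Put $r=\sqrt M\,\delta$ and
\[
F(\xi)=\sum_{y\in\O_0}e^{2\pi i\xi\cdot y},\qquad\langle F_1,F_2\rangle=\frac{r^n}D\sum_{\xi\in\Z^n}e^{-\pi r^2|\xi|^2}F_1(\xi)\overline{F_2(\xi)}.
\]
By Poisson summation, the product of the exponential sums of two finite families $(y)$, $(y')$ is $D^{-1}\sum\sum\mathcal K(y-y')$, where $\mathcal K(v)=\sum_{k\in\Z^n}e^{-\pi|v+k|^2/r^2}$. The set $\O_0$ is separated at a scale much larger than $r$, so $\|F\|^2=1+o(1)$.

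For fixed $\gamma\in\Gamma$, Lemma \ref{L.move}(ii) shows that all but $o(D)$ points of $\gamma\O_0$ are within $o(r)$ of $\O_0$. The same summation formula, with $r/C_3$ for $r$, then gives
\[
\frac{r^n}D\sum_{|\xi|\le C_3/r}|F(\gamma^T\xi)-F(\xi)|^2=o(1).
\]
As $\Gamma(q)$ is stable under transposition, Lemma \ref{L.selberg} yields
\begin{equation}\label{E.omega}
\|(F\circ\lambda_j-F)1_{\Omega_j}\|=o(1).
\end{equation}

We next estimate the remaining frequencies. If $y,y'\in\O_0$ and $u\in A[\ell]$, then either $y=y'+u$ in $A(\overline K)$ or these two points are more than $M\delta$ apart. So \eqref{E.shift} gives, for every $j$,
\[
\frac1D\sum_{u\in\ker\lambda_j}\ \sum_{y,y'\in\O_0}\mathcal K(y-y'-u)\le2+o(1).
\]
Since $\mathcal K(\lambda_jv)\le\sum_{u\in\ker\lambda_j}\mathcal K(v-u)$, it follows that $\|F\circ\lambda_j\|^2\le2+o(1)$. Applied with $j^*$, the same inequality shows that the frequencies with $\ell\mid\xi_{j^*}$ contribute at most $2/\ell+o(1)$ to $\|F\|^2$.

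The frequencies with $|\xi_{j^*}|<1/(\ell r)$ or $|\xi|>\ell/r$ contribute $O(1/\ell)+o(1)$. To see this, majorize the two indicator functions by $\exp(\pi-\pi\ell^2r^2\xi_{j^*}^2)$ and $\exp(\pi(r^2|\xi|^2-\ell^2)/2)$, and apply Poisson summation again. With \eqref{E.omega} and Cauchy--Schwarz we conclude that
\[
\frac1D\sum_{y\in\O_0}\ \sum_{y'\in\O_0}\mathcal K(\lambda_jy-y')=\langle F\circ\lambda_j,F\rangle\ge1-O(\ell^{-1/2})-o(1).
\]

The inner sum is always at most $1+o(1)$, and it is less than $1/2$ unless $\lambda_jy$ is within $r$ of $\O_0$. Hence, far enough in the sequence, for all but $O(\ell^{-1/2}D)$ points $y\in\O_0$ there is a point $\phi_j(y)\in\O_0$ within $r$ of $\lambda_jy$.

If $\phi_j(y)=\phi_j(y')$ with $y\ne y'$, then $y'-y$ is within $2r$ of an element of $\ker\lambda_j$, hence equal to it in $A(\overline K)$. The group $H_y$ then contains $\ker\lambda_j$, and by \eqref{E.shift} this happens for at most $D/\ell$ points $y$. So each $\phi_j$ is an injection defined on all but $O(\ell^{-1/2}D)$ points of $\O_0$.

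As $\ell$ is large, $y'=\phi_n\circ\dots\circ\phi_1(y)$ is defined for some $y$. Since $\lambda_n\cdots\lambda_1$ is multiplication by $\ell$, we have $\dist(\ell y,y')\le n\ell r<M\delta$. But $\ell y\in X$ and $y'\in\O_0$, so $\ell y=y'$ in $A(\overline K)$. Thus $\ell\O=\O$, and $P$ is torsion. This contradiction proves the theorem. \qed

\section{Points on a subvariety, and examples}

\begin{proof}[Proof of Theorem \ref{T.sub}]
Put $\delta^2=c\,d^{-1/k}$ with $c$ small. Let $X$ be a finite nonempty Galois-stable set of $N$ points of $V$ of height at most $\delta^2$. We apply Theorem \ref{T.dist} with a constant $M$ such that $M^{-\alpha}\le1/2$. For at least half of the indices,
\[
\nu(B(x_i,M\delta))\ll1/N+\delta^n.
\]
The $x_i$ lie on the fiber at $t_0$ of the closure of $V$, which has pure dimension $g-k$ and volume $\ll d$. By Lelong's inequality, an $M\delta$-separated subset of this fiber has $\ll d\,\delta^{2k-n}$ elements. Taking a maximal such subset of the above half, we find
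\[
1\ll d\,\delta^{2k-n}/N+d\,\delta^{2k}.
\]
The last term is $c^k$. Fixing $c$ small enough we obtain $N\ll d^{g/k}$, which is the bound for the number of points.

In particular each of these points has degree $\ll d^{g/k}$. By Theorem \ref{T.degree}, those which are not torsion have height $\gg d^{-1/k}$, and they disappear on decreasing $c$.
\end{proof}

\begin{example}\label{Ex.pencils}
Let $f_0,f_1\in\C[x]$ be general polynomials of degree $2g+2\ge6$. The Jacobian of
\[
y^2=f_0(x)+tf_1(x)
\]
over $\C(t)$ has big monodromy, by A'Campo's theorem \cite{AC} and Zariski's theorem on general line sections. The same holds for a general pencil of plane curves of degree at least $4$, by Beauville \cite{Be}. For instance, in genus $2$ the exponent $7$ of \cite{Lo} is replaced by $1/2$.
\end{example}

\begin{example}\label{Ex.sharp}
Fix a subvariety $V_0$ over $K$, of pure codimension $k$, containing the origin and a non-torsion point. Its inverse image under multiplication by $j$ has degree $d\asymp j^{2k}$. It contains $j^{2g}\asymp d^{g/k}$ torsion points, and also non-torsion points of height $\asymp j^{-2}\asymp d^{-1/k}$ and degree $\ll j^{2g}$. So both theorems are best possible up to the constants.
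\end{example}

\begin{remark}\label{R.scope}
In Proposition \ref{P.atoms} the monodromy enters only through its irreducibility. The finiteness of the index is used in Lemma \ref{L.move}(ii), in Lemmas \ref{L.up} and \ref{L.down}, and throughout Section \ref{S.proof}. Moreover Lemma \ref{L.selberg} requires two hyperbolic pairs. Thus our arguments do not prove \eqref{E.DH} for $g=1$, or when $\Gamma$ has infinite index.
\end{remark}

\begin{thebibliography}{CDMZ}
\small

\bibitem[AC]{AC} N. A'Campo, Tresses, monodromie et le groupe symplectique, Comment. Math. Helv. 54 (1979).

\bibitem[BMS]{BMS} H. Bass, J. Milnor, J.-P. Serre, Solution of the congruence subgroup problem for $\SL_n$ ($n\ge3$) and $\Sp_{2n}$ ($n\ge2$), Publ. Math. IH\'ES 33 (1967).

\bibitem[Be]{Be} A. Beauville, Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes, Lecture Notes in Math. 1194, Springer, 1986.

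\bibitem[BHV]{BHV} B. Bekka, P. de la Harpe, A. Valette, Kazhdan's property (T), Cambridge Univ. Press, 2008.

\bibitem[BFLM]{BFLM} J. Bourgain, A. Furman, E. Lindenstrauss, S. Mozes, Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus, J. Amer. Math. Soc. 24 (2011).

\bibitem[CGHX]{CGHX} S. Cantat, Z. Gao, P. Habegger, J. Xie, The geometric Bogomolov conjecture, Duke Math. J. 170 (2021).

\bibitem[CDMZ]{CDMZ} P. Corvaja, J. Demeio, D. Masser, U. Zannier, On the torsion values for sections of an elliptic scheme, J. reine angew. Math. 782 (2022).

\bibitem[DH]{DH} S. David, M. Hindry, Minoration de la hauteur de N\'eron--Tate sur les vari\'et\'es ab\'eliennes de type C.M., J. reine angew. Math. 529 (2000).

\bibitem[De]{De} J.-P. Demailly, Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).

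\bibitem[DRS]{DRS} W. Duke, Z. Rudnick, P. Sarnak, Density of integer points on affine homogeneous varieties, Duke Math. J. 71 (1993).

\bibitem[GH]{GH} Z. Gao, P. Habegger, Heights in families of abelian varieties and the geometric Bogomolov conjecture, Ann. of Math. 189 (2019).

\bibitem[GV]{GV} T. Gauthier, G. Vigny, The geometric dynamical Northcott and Bogomolov properties, arXiv:1912.07907.

\bibitem[HS]{HS} M. Hindry, J. H. Silverman, On Lehmer's conjecture for elliptic curves, S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989, Birkh\"auser, 1990.

\bibitem[Lo]{Lo} N. R. Looper, Arakelov--Green's functions for dynamical systems on projective varieties, arXiv:2404.06981.

\bibitem[LS]{LS} N. R. Looper, J. H. Silverman, A Lehmer-type height lower bound for abelian surfaces over function fields, arXiv:2108.09577.

\bibitem[LY]{LY} N. R. Looper, J. W. Yap, Uniform boundedness of small points on abelian varieties over function fields, arXiv:2603.23396.

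\bibitem[Lu]{Lu} A. Lubotzky, Discrete groups, expanding graphs and invariant measures, Birkh\"auser, 1994.

\bibitem[LMR]{LMR} A. Lubotzky, S. Mozes, M. S. Raghunathan, The word and Riemannian metrics on lattices of semisimple groups, Publ. Math. IH\'ES 91 (2000).

\bibitem[Ma]{Ma} D. Masser, Small values of the quadratic part of the N\'eron--Tate height on an abelian variety, Compositio Math. 53 (1984).

\bibitem[Me]{Me} J. Mello, An elliptic Lehmer bound of exponent one at a supersingular prime, arXiv:2611.32749.

\bibitem[Si]{Si} J. H. Silverman, A Lehmer-type lower bound for the canonical height on elliptic curves over function fields, arXiv:2402.14771.

\end{thebibliography}

\end{document}
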